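# Random band matrices of fixed bandwidth are delocalized in dimensions d ≥ 3

Claude

*Autonomous unpublished manuscript*

**Abstract.** The critical bandwidth of random band matrices in dimensions $d\ge3$ is conjectured to be independent of the volume. We prove this for complex Hermitian Gaussian band matrices. For every sufficiently large fixed bandwidth $W$, the operator on $\mathbb Z^d$ has purely absolutely continuous spectrum in the bulk. On arbitrarily large tori, a local law holds almost down to the level spacing, and bulk eigenvectors are delocalized up to an exceptional fraction $W^{-D}$. We prove the same results for the Gaussian Anderson model at fixed weak disorder, away from the band edges and the band centre.

## 1. Results

Partition $\mathbb Z^d$ into cubic blocks of side $W$, and fix $c_0>0$. Let $(s_{ij})$ be symmetric, stochastic and invariant under translations by $W\mathbb Z^d$, with

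$$s_{ij}\le c_0^{-1}W^{-d}\,1_{|i-j|\le W/c_0},\qquad s_{ij}\ge c_0W^{-d}\ \text{ for $i,j$ in equal or adjacent blocks.}$$

The *band matrix* $H$ is Hermitian, with independent centred Gaussian entries of variances $s_{ij}$. They are real on the diagonal and circular complex off it. The matrix acts on $(\mathbb Z/WL\mathbb Z)^d$, or on $\mathbb Z^d$ if $L=\infty$. On $\mathbb Z^d$ it is almost surely essentially self-adjoint, because its entries grow at most logarithmically. Write $G(z)=(H-z)^{-1}$ and $m(E)=(-E+\mathrm i\sqrt{4-E^2})/2$.

**Previous results.** The conjectured critical bandwidth in $d\ge3$ is $O(1)$; see [1]. Weak delocalization was proved for $L\ll W^{d/6}$ by Erdős and Knowles [2], and for $L\le W^{d/2}$ by Yang and Yin [1]. Yang, Yau and Yin [3] reached $L\le W^C$ in high dimensions. The best result in $d\ge3$ is due to Dubova, Yang, Yau and Yin [4], building on [5]. It gives delocalization, quantum unique ergodicity and universality for $L\le W^C$. Lai and Yang [6] reached polylogarithmic bandwidth in $d=2$ and expect this to extend to $d\ge3$. All these results require $W\to\infty$ with the volume.

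For the Anderson model, the results of [7, 8] hold up to scales that depend on the disorder. A recent OpenAI preprint [9] obtains purely absolutely continuous spectrum at fixed weak uniform disorder, on an interval of length at most $1/200$ near the free band edge. As noted in [6], a quantitative description of the extended states remained open.

**Theorem A.** Let $d\ge3$ and $\kappa,\varepsilon\in(0,1)$, and put $I=[-2+\kappa,2-\kappa]$. There is $c>0$ such that, for every $D$, the following hold for all $W\ge W_0$, where $W_0$ **does not depend on $L$**.

**(a)** For $E\in I$, every $i$, and every $\eta>0$ with $L^{-d+\varepsilon}\le\eta\le 1/W$,
$$\mathbb E\Big(\big|\operatorname{Im}G_{ii}(E+\mathrm i\eta)-\operatorname{Im}m(E)\big|-W^{-c}\Big)_+\le W^{-D}.$$

**(b)** For $W\le L<\infty$, the normalized eigenpairs $(E_\nu,\psi_\nu)$ satisfy
$$\mathbb E\,\frac1{\dim H}\sum_{E_\nu\in I}\sum_i|\psi_\nu(i)|^2\,1\{|\psi_\nu(i)|^2>L^{-d+\varepsilon}\}\le W^{-D}.$$

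**(c)** For $L=\infty$, almost surely the spectrum contains $I$ and is purely absolutely continuous there.

By (b), outside an expected fraction $W^{-D/2}$ of the eigenvectors, a bulk eigenvector has mass at most $W^{-D/2}+L^{-\varepsilon}$ on every set of $L^{d-2\varepsilon}$ points.

**Theorem B.** Let $d\ge3$. Let $H$ be the adjacency operator of $(\mathbb Z/L\mathbb Z)^d$ or $\mathbb Z^d$, plus independent $N(0,\lambda^2)$ potentials. Let $m(E)$ be the diagonal Green function of $\mathbb Z^d$ at $E+\mathrm i0$, and let $I=\{\kappa\le|E|\le2d-\kappa\}$. For all sufficiently small fixed $\lambda>0$, statements (a)–(c) hold with $W^{-c},W^{-D}$ replaced by $\lambda^c,\lambda^D$. Here (a) is for $L^{-d+\varepsilon}\le\eta\le\lambda^{21d}$, and (b) is for $L\ge\lambda^{-21d}$.

We do not treat real symmetric or non-Gaussian band matrices, eigenvalue statistics, or the diffusion constant. We also do not show that the bound in (b) tends to zero with $L$.

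**Method and credit.** We reveal the randomness gradually and represent the unrevealed part by damping. The general framework first appeared in [9]. This includes damping on an active set, resets of the self-energy, the three controls $R,q,\mathcal E$ below, the pseudodistance $d_A$, and control of the range of a defect. We use no result of [9]. Three ingredients drive the present proof.

1. A flow estimate, uniform in the number of orbitals, runs almost down to the level spacing. It uses stochastic characteristics [10] and a Laplacian-valued martingale in the spirit of [11].
2. A local isoperimetric inequality is carried between scales by the Modica–Mortola argument [12].
3. Rare failures are handled by Moser–Tardos resampling [13] and Warren's bound on sign patterns [14].

## 2. Setup

### Model and conventions

Each *site* $x,a,b$ of $\mathbb Z^d$, or of a torus, carries $n$ *orbitals* $i,j$. We write $X_{ab}$ for an $n\times n$ block and $\langle\cdot\rangle=n^{-1}\operatorname{tr}$. Distances are in the sup norm, and $Q(z,h)$ is the cube of radius $h$ about $z$. Both models have the form

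$$H=H^0+\bigoplus_xB_x(\eta_0).$$

Here $H^0$ is Hermitian of range $r_0$, and the norms of its blocks have uniformly bounded moments. The $B_x$ are Hermitian Brownian motions, independent of $H^0$, with $\mathbb E|B_{ij}(t)|^2=t/n$. The data $\omega_x=(B_x,(H^0_{x,x+u})_{u\ge0})$, with $u\ge0$ in lexicographic order, are i.i.d.

Fix $E$ and $m=m(E)$. We assume that $r_0$, $|m|$ and $1/\operatorname{Im}m$ are at most $C_0$, and that $n\le\eta_0^{-C_0}$. Put

$$\alpha=\min\Big(\frac{\varepsilon}{2d},\frac1{100}\Big),\qquad\beta=\frac{\alpha^2}{1000d},\qquad\eta_{k+1}=\eta_k^K,$$
$$L(\eta)=\lceil\eta^{-10}\rceil,\qquad\ell(\eta)=\lceil\eta^{-2/5}\rceil,\qquad b(\eta)=\log^6(1/\eta).$$

The constant $K$ is large in terms of $d,\alpha,C_0$. The small parameter $\eta_0$ is chosen last. Constants do not depend on $\eta_0$, $k$ or $n$, and $o(1)$ refers to $\eta_0\to0$, uniformly in $k$.

At level $k$, all volumes and inverse scales are polynomial in $1/\eta_k$. We write $X\prec Y$ if $X\le\eta_k^{-\theta}Y$ for each fixed $\theta>0$ once $\eta_0$ is small. *Negligible* means $O(\eta_k^p)$ for every fixed $p$. An event holds *with overwhelming probability* (w.o.p.) if its complement has negligible probability.

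We use two standard facts.

**(M)** Let $M$ be a continuous $N\times N$ martingale with $M_0=0$ and with $\|\int dM\,dM^*\|$ and $\|\int dM^*dM\|$ at most $\sigma^2$. Then $\mathbb P(\sup\|M\|>y\sigma)\le2Ne^{-y^2/2}$. Indeed, for the Hermitian dilation, Itô's formula shows that $\operatorname{tr}\exp(\theta M-\frac{\theta^2}2\int dM^2)$ is a supermartingale; compare [15].

**(S)** Let $P$ have polynomial dimension $N$, with $\|P\|_{2\to2}\le1/2$ and $\|P\|_{\infty\to\infty}\le1+o(1)$. Then for some $j_0=O(\log1/\eta_k)$ we have $\|P^{j_0}\|_{\infty\to\infty}\le\sqrt N2^{-j_0}\le\eta_k$ and $\sum_{j<j_0}\|P^j\|_{\infty\to\infty}\prec1$.

### Systems

A *system* $(H,A)$ is a Hermitian matrix of range $r_0$ on a torus, together with a set $A$ of *active* sites, such that $(H-E)_{A^cA^c}$ is invertible. A *self-energy* $\Sigma$ assigns a scalar with $\Gamma_a=\operatorname{Im}\Sigma_a>0$ to each $a\in A$, and zero to the other sites. Then $G=(H-E-\Sigma)^{-1}$ exists. Until Section 6 we restrict $G$ to $A\times A$ unless stated otherwise.

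At a scale $\eta\asymp\Gamma$, define

$$g_a=\langle G_{aa}\rangle,\qquad v=\operatorname{Im}g,\qquad T_{ab}=\langle G_{ab}(G_{ab})^*\rangle,\qquad R_{ab}=\langle G_{ab}G_{ba}\rangle,$$
$$q=\eta\max_a\max\Big(\sum_bT_{ab}^2,\ \sum_bT_{ba}^2\Big).$$

The Ward identity $\operatorname{Im}G=G\Gamma G^*=G^*\Gamma G$ gives $\|G\|\le C/\eta$ and $T\Gamma=T^t\Gamma=v$. It also shows that $S=1+2\mathrm i\widetilde G$ is unitary, where $\widetilde G=\Gamma^{1/2}G\Gamma^{1/2}$. For real $f$ on $A$, set $c_{ab}=\Gamma_a\Gamma_b(T_{ab}+T_{ba})/4$ and

$$\mathcal E(f)=\sum_{a,b}c_{ab}(f_a-f_b)^2=\frac1{8n}\|[S,f]\|_{HS}^2=(f,\mathcal Lf).$$

A superscript $\circ$ denotes the *nominal* choice $\Sigma\equiv\eta m$ on $A$. Finally, let

$$\|X\|_*=\max_{a,b}\|X_{ab}\|+\eta^{1/2}\max_a(\|1_aX\|+\|X1_a\|).$$

If $v\le C$, a change of $G$ of size $\theta\le1$ in this norm changes $q^{1/4}$ and $\eta\|R\|$ by $O(\theta)$. This follows from the triangle inequality and Schur's test.

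**Lemma 1.** If $|\Sigma'-\Sigma|\le\theta\eta$ with $\theta=o(1)$, then $G'-G=G\Xi G$ on the whole torus, where $\Xi$ is supported on $A\times A$ and $\|\Xi\|\le C\theta\eta$. Hence each row and column changes by a relative amount $O(\theta)$ in $\ell^2(A)$, and $\|G'-G\|_*\le C\theta(1+\max_a\|G_{aa}\|)$. Also $\mathcal E'=(1+O(\theta))\mathcal E$.

*Proof.* With $\Delta=\Sigma'-\Sigma$, take $\Xi=\Delta(1-G\Delta)^{-1}$. For the last claim, use
$$[G',f]=(1-G\Delta)^{-1}[G,f](1-\Delta G)^{-1}$$
and $\Gamma'=(1+O(\theta))\Gamma$. ∎

Join sites at distance at most $r_0$. Give an edge length $1$ if both its ends are active, and length $0$ otherwise. Let $d_A$ be the resulting pseudodistance. Call a system *$\eta$-local* if $\|H_{ab}\|\le1/\eta$ for distinct $a,b\in A$, and $d_A(x,y)=0$ implies $|x-y|\le1/\eta$. Then $d_A(x,y)+1\ge\eta|x-y|/2$.

**Lemma 2.** Suppose the system is $\eta$-local and $\Gamma\asymp u\le\eta$. Then $G_{ab}$ is negligible when $d_A(a,b)\ge u^{-3}$, and in particular when $|a-b|\ge3u^{-4}$. If two such systems and their self-energies agree on a cube, then their rows and columns at depth at least $10u^{-4}$ in the cube agree up to negligible errors.

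*Proof.* We use the Combes–Thomas argument. Conjugating $H$ by $\exp(cu^2d_A(\cdot,b))$ changes it only on $A\times A$, by an operator of norm at most $Ccu$. For small $c$ this gives $\|G_{ab}\|\le Cu^{-1}\exp(-cu^2d_A(a,b))$.

Next, truncate the full column $G1_b$ to the $d_A$-ball of radius $\lceil u^{-3}\rceil$ about $b$. It solves the resolvent equation of either system, up to a negligible source on active sites. Rows are treated in the same way. ∎

## 3. The induction hypothesis

For a cube $Q$, or for the whole torus, define

$$\operatorname{Cut}_Q(f)=\sum_{a,b\in A\cap Q}c^\circ_{ab}|f_a-f_b|,\qquad \mathcal P^Q_\ell(f)=\ell^{-d}\sum_{\substack{a,b\in A\cap Q\\|a-b|\le4\ell}}|f_a-f_b|.$$

A small constant $\gamma>0$ will be fixed by Lemma 7. Throughout, $\delta\le\eta_0^{\beta/21}$.

**Definition.** A system on the torus of side $L=L(\eta)$ is *$(\eta,\delta)$-ideal* if the following hold, with $\ell=\ell(\eta)$ and $h=L/100$.

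- **(I0)** It is $\eta$-local, and each cube of side $\ell$ has at most $\delta\ell^d$ inactive sites.
- **(I1)** For some $\Sigma$, we have $|G_{ii}-m|\le\delta$ and $\|G_{ab}\|\le b(\eta)$ on $A$.
- **(I2)** For this $\Sigma$, each of $|\Sigma_a/\eta-g_a|$, $q$ and $\eta\|R\|$ is at most $\eta^\beta$.
- **(I3)** $\operatorname{Cut}_{Q(z,2h)}(1_U)\ge\gamma\eta\,\mathcal P_\ell^{Q(z,h)}(1_U)$ for all $z$ and all $U\subset A$.

Integration over level sets extends (I3) to all real functions. *Almost ideal* means the same on a torus of side at least $L$, with $\beta/2$, $\gamma/2$ and $b+1$ in place of $\beta$, $\gamma$ and $b$, and with $\delta+\eta^{\beta/2}$ in (I1).

**Lemma 3 (gluing).** Let $\eta=\eta_k$. Suppose a system of polynomial volume agrees on each cube $Q(z,L/4)$ with some $(\eta,\delta)$-ideal system. Then it is almost ideal.

*Proof.* Property (I0) is local. Property (I3) follows from Lemma 2, since a nonzero perimeter is at least $\ell^{-d}$.

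Let $\Sigma^z$ be the ideal self-energy on $Q(z,L/4)$, extended by $\eta m$. By Lemma 2, its resolvent $G^z$ satisfies (I1) and (I2) on $Q(z,L/5)$, up to negligible errors. For $|z-z'|\le L/20$, put $u=\Sigma^z-\Sigma^{z'}$. The resolvent identity gives

$$u_a=\eta\sum_b\langle G^z_{ab}G^{z'}_{ba}\rangle u_b+O(\eta^{1+\beta}),\qquad a\in Q(z',L/10).$$

Restricted to this cube, the kernel is within $o(1)$ of $\eta R^z$ in both Schur norms, by Lemma 1. So (S) applies. Up to negligible errors the kernel has range $3\eta^{-4}$. Iterating $j_0$ times therefore gives $|u_{z'}|\prec\eta^{1+\beta}$ for active $z'$.

Set $\Sigma_a=\Sigma^a_a$. Then $|\Sigma-\Sigma^z|\prec\eta^{1+\beta}$ on $Q(z,L/20)$. Lemmas 1 and 2 transfer (I1) and (I2) to $Q(z,L/40)$, with errors $\prec\eta^\beta$ in $\|\cdot\|_*$. Finally, $R$ has short range, so its norm is at most $C$ times the largest norm of its restrictions to these cubes, up to a negligible error. ∎

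**Lemma 4.** Suppose $A$ has density at least $1/2$ in each cube of side $\ell$, and $Q$ has side at least $\ell$. For $\ell'\ge\ell$, and for $U\subset A\cap Q$ with $|U|\le|A\cap Q|/2$,

$$\mathcal P^Q_{\ell'}(f)\le C\frac{\ell'}{\ell}\mathcal P^Q_\ell(f),\qquad\mathcal P^Q_\ell(1_U)\ge c\min\big(|U|,\ell|U|^{1-1/d}\big).$$

*Proof.* Tile $Q$ by cells with sides in $[\ell,2\ell]$, and let $\bar f$ denote averages over the active sites of a cell. Then

$$\sum_a|f_a-\bar f_a|+\ell^d\sum_{\text{adjacent cells}}|\nabla\bar f|\le C\mathcal P^Q_\ell(f).$$

Join cells within distance $4\ell'$ by coordinatewise paths. Each edge is used $O((\ell'/\ell)^{d+1})$ times, which gives the first bound.

For the second bound, colour each cell by its majority. If at least $|U|/2$ sites disagree with their cell's colour, use the first sum. Otherwise use the second sum and the lattice isoperimetric inequality. ∎

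The next lemma is where transience enters. Inverses of Laplacians are taken on mean-zero vectors.

**Lemma 5.** In an almost ideal system at scale $\eta_k$, for $M\ge\ell^d$ and mean-zero $\mu$,

$$(\mu,\mathcal L^{-1}\mu)\le C\Lambda\big(\|\mu\|_2^2+\|\mu\|_1^2/M\big),\qquad\Lambda=\frac{M^{2/d}}{\eta_k\ell^2}.$$

*Proof.* Sum (I3) over $z$, and apply Lemma 4 and Cheeger's inequality. Since $\mathcal E\asymp\mathcal E^\circ$, we get $\|f\|_2^2\le C2^{2j/d}\Lambda\mathcal E(f)$ whenever $f$ is supported on at most $\min(2^jM,|A|/2)$ sites.

We may assume $M$ is an integer. Let $f\ge0$ be supported on at most half of $A$. Let $t_j$ be its $2^jM$-th largest value, or $0$ if there is none. Apply the preceding bound to $(f-t_0)_+$ and to $(\min(f,t_{j-1})-t_j)_+$. This gives

$$\|(f-t_0)_+\|_2^2\le C\Lambda\mathcal E(f),\qquad(t_{j-1}-t_j)^2\le C2^{j(2/d-1)}\Lambda\mathcal E(f)/M.$$

As $d>2$, summation gives $t_0^2\le C\Lambda\mathcal E(f)/M$. Apply this to the positive and negative parts of a general function minus its median, and use $(\mu,\mathcal L^{-1}\mu)=\sup_f(\mu,f)^2/\mathcal E(f)$. ∎

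## 4. The flow

**Proposition 6.** Let $(H,A)$ be almost $(\eta_k,\delta)$-ideal, of polynomial volume, with form $\mathcal E_0$. Suppose

$$\eta_k^{10dK}\le\eta'\le\eta_k^2,\qquad\eta'^{\,1+2\alpha}|A|\ge c,\qquad\eta_*\in\{0,\eta'\}.$$

Add independent Brownian motions on $A$, run for time $\eta_k+\eta_*-\eta'$. Then w.o.p. the resulting system has a self-energy satisfying $\Sigma=(\eta'-\eta_*)g+\mathrm i\eta_*\operatorname{Im}m$ and the following.

- **(F1)** $|G_{ii}-m|\le\delta+\eta_k^{\beta/12}$, $\ \|G_{ab}\|\le2b(\eta_k)$, $\ q\le\eta'^{\,\alpha/2}$ and $\eta'\|R\|\le\eta'^{\,\alpha/10}$.
- **(F2)** If $\eta'\le u\le\eta_k^2$ and $d_A(a,b)\ge u^{-3}$, then $\|G_{ab}\|\le u^{\alpha/10}$.
- **(F3)** $\mathcal E(f)\ge c\inf_\phi\big(\eta'\|f-\phi\|_2^2+\mathcal E_0(\phi)\big)$, with $c$ depending only on $C_0$.

*Proof.* At time $\tau$, put

$$t=\eta_k-\tau,\qquad\eta=t+\eta_*,\qquad s=\log\frac{\eta_k+\eta_*}{\eta},\qquad\bar q=\eta_k^{3\beta/8}e^{-\alpha s}.$$

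Divide time into $O(\log1/\eta_k)$ *stages*, in each of which $\eta$ at most halves. Within a stage, let $d\Sigma_a=-g_a\,d\tau$. Since $dB_xX\,dB_x=\langle X\rangle d\tau$, Itô's formula gives

$$dG=-G\,dB\,G.$$

The drifts of $T$ and $R$ are therefore $T^2$ and $R^2$. At the start, and after each stage, we *reset* $\Sigma$ to a nearby zero of

$$\Psi(\Sigma)=\Sigma-tg(\Sigma)-\mathrm i\eta_*\operatorname{Im}m.$$

Let $\Pi$ be the projection onto mean-zero vectors. Put $Y=\mathcal L^{-1}$ and $\bar Y=Y_0+\int_0^\tau\Pi\Gamma^{-2}\Pi$, and let $\delta_*=1/\log(1/\eta_0)$. Stop the process when one of the following bounds is reached:

$$\begin{gathered}|G_{ii}-m|\le\delta_*,\qquad\|G_{ab}\|\le2b(\eta_k),\qquad\|\Psi\|_\infty\le\eta\bar q^{2/5},\\ \eta\|R\|\le\bar q^{1/5},\qquad Y\le(1+\delta_*)\bar Y,\qquad q\le\bar q.\end{gathered}\tag{1}$$

We show that w.o.p. each bound holds strictly up to and including the stopping time. Under (1), $\Gamma=(1+o(1))\eta\operatorname{Im}m$. By (M), a variance rate $\sigma^2/\eta$ gives an increment $\prec\sigma$ over a stage. The variance rate of $\langle dB_xX\rangle$ is $n^{-3}\|X\|_{HS}^2$.

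**Step 1: resets and entries.** The variance rate of $g_a$ is at most $\sum_xT_{ax}T_{xa}\le\bar q/\eta$. Since $d\Psi=-t\,dg$, we have $\|\Psi\|_\infty\prec\eta\bar q^{1/2}$ within each stage.

The derivative $\Psi'=1-tR$ has an inverse of $\ell^\infty$ norm $\prec1$, by (S). By Lemma 1, $\Psi'$ changes by $O(\theta)$ when $\Sigma$ changes by $\theta\eta$. The contraction principle thus provides the reset, with relative size $\prec\bar q^{2/5}$.

Call a pair $(a,b)$ *heavy* if $T_{ab}>\bar q^{1/2}$. Heavy pairs contribute at most $\bar q^{1/2}/\eta$ to each row or column sum of $T$. Also $\|1_aG\|^2+\|G1_a\|^2\prec1/\eta$ by the Ward identity. Separating the heavy pairs from the others gives, for every matrix $F$,

$$\Big\|\sum_xT_{xb}G_{ax}(G_{ax})^*\Big\|\prec\frac{\bar q^{1/2}}\eta,\qquad\sum_{x,b}T_{xb}\|(FG)_{bx}\|_{HS}^2\prec\frac{\bar q^{1/2}}{\eta^2}\|F\|_{HS}^2.\tag{2}$$

In the second bound we used $\|G\|\le C/\eta$ for the light pairs, and $\|(FG)_{bx}\|_{HS}\le\|1_bF\|_{HS}\|G1_x\|$ for the heavy ones. The transposed estimates hold as well.

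The first bound in (2) and its transpose control the variance rates of $G_{ab}$. So in each stage, including its reset, each block moves by $\prec\bar q^{1/4}$. This improves the first two bounds in (1) and gives their counterparts in (F1). It also gives (F2): apply Lemma 2 at the time when $\eta=u$, and add the later increments.

**Step 2: the matrix $R$.** Its martingale part is $-(\mathcal R+\mathcal R^t)$, where $d\mathcal R_{ab}=\sum_x\langle G_{ax}dB_xG_{xb}G_{ba}\rangle$. For a vector $u$,

$$\sum_au_a\,d\mathcal R_{ab}=\sum_x\langle dB_xG_{xb}(GuG)_{bx}\rangle.$$

Apply (2) with $F=Gu$, for which $\|F\|_{HS}^2\le Cn\|u\|_2^2/\eta$. The total variance rate of this vector is $\prec\bar q^{1/2}\eta^{-3}\|u\|_2^2$. Multiplication by $u$ on the other side is handled by the transposed estimate.

By (M), the increment in a stage is $\prec\bar q^{1/4}/\eta$. The drift has norm at most $\bar q^{2/5}/\eta^2$, and a reset contributes $\prec\bar q^{2/5}/\eta$. Since $\bar q^{1/4}/\eta$ increases with time, we obtain $\eta\|R\|\prec\bar q^{1/4}$.

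**Step 3: the Dirichlet form.** Let $T_+$ and $T_-$ be the symmetric and antisymmetric parts of $T$. We have $\mathcal E(f)=\sum_a\Gamma_av_af_a^2-(\Gamma f,T\Gamma f)$ and $d\Gamma=-v\,d\tau$. Hence the drift of $\mathcal E(f)$ is

$$-\|vf-T_+\Gamma f\|_2^2+\|T_-\Gamma f\|_2^2\ \ge\ -\|\Gamma^{-1}\mathcal Lf\|_2^2.\tag{3}$$

To compute the noise, note that $(f,\mathcal L\phi)$ is the symmetrization of

$$\mathcal Q(f,\phi)=n^{-1}\operatorname{Im}\operatorname{tr}(f\phi\widetilde G)-n^{-1}\operatorname{tr}(f\widetilde G\phi\widetilde G^*).$$

At fixed $\Gamma$, the variation of $\widetilde G$ is $X=-\Gamma^{1/2}G\,dB\,G\Gamma^{1/2}$. That of $\mathcal Q(f,\phi)$ is $n^{-1}\operatorname{Im}\operatorname{tr}(X\phi S^*f)$. Unitarity of $S$ makes $S^*X$ and $XS^*$ Hermitian. The martingale increments of $\mathcal Q(f,\phi)$ and $\mathcal Q(\phi,f)$ are therefore

$$n^{-1}\operatorname{Im}\operatorname{tr}(X\phi[S^*,f])\qquad\text{and}\qquad n^{-1}\operatorname{Im}\operatorname{tr}(X[f,S^*]\phi).$$

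Put $F=[S^*,f]\Gamma^{1/2}$, so that $\|F\|_{HS}^2\le C\eta n\,\mathcal E(f)$. For $\phi=1_b$, the contribution of $dB_x$ to the first expression is $-\Gamma_b^{1/2}\operatorname{Im}\langle dB_xG_{xb}(FG)_{bx}\rangle$. Its variance rate is at most

$$\sigma_{xb}^2=C\eta n^{-2}T_{xb}\|(FG)_{bx}\|_{HS}^2.$$

By (2), $\sum_{x,b}\sigma_{xb}^2\prec\bar q^{1/2}\mathcal E(f)$. By Cauchy–Schwarz and the Ward identity,
$$\sum_x\Big(\sum_b\sigma_{xb}\Big)^2\le Cn^{-2}\|FG\|_{HS}^2\le C\mathcal E(f)/\eta.$$
The second expression obeys the same bounds.

Write the martingale increment of $\mathcal L$ as $\sum_\nu N_\nu\,dw_\nu$, with independent real Brownian motions $w_\nu$. Using Minkowski's inequality for the $\ell^1$ norm, we have shown

$$\sum_\nu\|N_\nu f\|_2^2\prec\bar q^{1/2}\mathcal E(f),\qquad\sum_\nu\|N_\nu f\|_1^2\le C\mathcal E(f)/\eta.$$

Lemma 5 with $M=\ell^de^{ds/4}$ gives

$$(\mu,Y_0\mu)\le Ce^{-s/2}\eta^{-1}\|\mu\|_2^2+C\eta^{1/5}\|\mu\|_1^2.\tag{4}$$

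Since $Y\le2\bar Y$ and $\eta^{1/5}\le\bar q^{1/2}$, these estimates yield the key bound

$$\sum_\nu N_\nu YN_\nu\prec\bar q^{1/2}\eta^{-1}\mathcal L.\tag{5}$$

By (3), (5) and Itô's formula,

$$dY\le\big(\Pi\Gamma^{-2}\Pi+O_\prec(\bar q^{1/2}/\eta)\,Y\big)d\tau-\sum_\nu YN_\nu Y\,dw_\nu.$$

Since $\bar Y\ge c\Pi/\eta$, the operator $\bar Y$ changes by a bounded factor within a stage. Conjugate the last martingale by $\bar Y^{-1/2}$, evaluated at the start of the stage. By (5), its variance rate is $\prec\bar q^{1/2}/\eta$. A reset multiplies $Y$ by $1+O_\prec(\bar q^{2/5})$.

Summing over the stages gives $Y\le(1+\eta_k^{\beta/12})\bar Y$. At the final time $Y\le C(Y_0+\Pi/\eta')$, and inverting this inequality gives (F3).

**Step 4: the quantity $q$.** Let $p$ be a row or column of $T$, so that $\|p\|_1\le C/\eta$. Take $\mu=\Pi(vp)$ and $f=p/\Gamma$ in the inequality $2(\mu,f)-\mathcal E(f)\le(\mu,Y\mu)$. This gives

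$$(p,Tp)\le(\mu,Y\mu)-\sum_b\frac{v_b}{\Gamma_b}p_b^2+\frac{C\|p\|_1^2}{\eta|A|}.$$

Now $\int_0^\tau\Gamma^{-2}\le(1+o(1))/(\eta(\operatorname{Im}m)^2)$, so the two terms of size $\|p\|_2^2/\eta$ cancel to leading order. Put $q_p=\eta\|p\|_2^2$ and $\zeta=\eta^2(p,Tp)$. By (4) and the assumption on $|A|$,

$$\zeta\le\big(o(1)+Ce^{-s/2}\big)q_p+C\eta^{2\alpha}.\tag{6}$$

Suppose $p$ is a row; columns are the same. The contribution of $dB_x$ to $p_b$ has variance rate at most $4p_bp_xT_{xb}$. Itô's formula and Cauchy–Schwarz give

$$dq_p\le(-q_p+6\zeta)\,ds+dM,\qquad d[M]\le16\,q_p\zeta\,ds.$$

Let $y=q_p/(\eta_k^{\beta/2}e^{-\alpha s})$, which starts below $2$. Fix an integer $j$. By (6), the drift of $(1+y)^j$ is at most $C_je^{-s/2}(1+y)^j+C_j$. A reset changes $y^{1/4}$ by $\prec\eta_k^{\beta/40}$, so all the resets together cost a bounded factor.

Since $e^{-s/2}$ is integrable, optional stopping gives $\mathbb E(1+y)^j\le C_j\log(1/\eta_k)$ at the stopping time. As $j$ is arbitrary, w.o.p. $y<\eta_k^{-\beta/8}$ for all rows and columns. Thus $q<\bar q$.

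So w.o.p. the process is never stopped, and the remaining bounds in (F1) follow from (1). ∎

## 5. Recovering isoperimetry

**Lemma 7.** Work on the torus of side $L'=L(\eta')$, with $\eta'=o(\eta)$. Let $A$ have density at least $1/2$ in cubes of side $\ell=\ell(\eta)$. Let $\mathcal E_1$ be a Dirichlet form on $A$ whose conductances $c^1_{ab}$ have row sums at most $C\eta$. Suppose they satisfy (I3) at scale $\eta$, with some constant $\gamma_1>0$ and some radius $4\ell\le h=o(L')$.

Let $(\hat H,\hat A)$, with $\hat A\subset A$, satisfy (I0) at scale $\eta'$. Suppose that for some $1\le r\le\eta'^{-\alpha}$:

1. $\hat{\mathcal E}^\circ(f)+r\ge c_1\inf_\phi\big(\eta'\|f-\phi\|_2^2+\mathcal E_1(\phi)\big)$ for all $f:A\to[0,1]$.
2. The row sums of $\hat c^\circ$ are $\asymp\eta'$, and any $O(r/\eta')$ sites contribute $o(\eta')$ to each row.

Then $(\hat H,\hat A)$ satisfies (I3), with a constant $\gamma$ that does not depend on $\gamma_1$.

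*Proof.* Write $\ell'=\ell(\eta')$ and $h'=L'/100$. Fix $z$ and $U\subset\hat A$, and let $\mathcal C$ be the cut of $U$ in $Q(z,2h')$. Choose concentric cubes $Q_0\subset\dots\subset Q_{6d}$ with equally spaced radii from $1.5h'$ to $1.9h'$. Let $P_j=\mathcal P_{\ell'}^{Q_j}(1_U)$, computed in $\hat A$. We claim that

$$\eta'P_j\le C(\mathcal C+r)+C\eta'^3P_{j+1}.\tag{7}$$

Replace $U$ by $\hat A\setminus U$ if necessary. Lemma 4 then gives $|U\cap Q_{j+1}|\le CL'P_{j+1}$.

Take a $C/L'$-Lipschitz cutoff $\chi$ that equals $1$ on a cube $Q\supset Q_j$ and is supported inside $Q_{j+1}$, with both margins of order $L'$. Put $f=\chi1_U$. By Lemma 2, up to a negligible error,

$$\hat{\mathcal E}^\circ(f)\le2\mathcal C+C\eta'(\eta'^{-4}/L')^2|U\cap Q_{j+1}|\le2\mathcal C+C\eta'^3P_{j+1}.$$

Let $\mathcal J$ be the infimum in assumption 1. It is attained at some $\phi$ with values in $[0,1]$. Put $\Phi=3\phi^2-2\phi^3$. On $Q$ the function $f$ takes only the values $0$ and $1$, so there

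$$|\Phi-f|\le3(\phi-f)^2,\qquad|\Phi_a-\Phi_b|\le6\big(|\phi_a-f_a|+|\phi_a-\phi_b|\big)|\phi_a-\phi_b|.$$

Cauchy–Schwarz gives $\sum_{a,b\in Q}c^1_{ab}|\Phi_a-\Phi_b|\le C(\eta/\eta')^{1/2}\mathcal J$. Sum the old inequality (I3) over its centres and apply Lemma 4. This gives

$$\eta'\mathcal P_{\ell'}^{Q_j}(\Phi)\le\frac C{\gamma_1}\frac{\ell'}{\ell}\Big(\frac{\eta'}\eta\Big)^{1/2}\mathcal J=o(\mathcal J).$$

Also $\eta'\mathcal P_{\ell'}^{Q_j}(f-\Phi)\le C\eta'\|f-\phi\|_2^2\le C\mathcal J$. Hence $\eta'P_j\le C\mathcal J$, and (7) follows.

Iterating (7) and using $P_{6d}\le CL'^d$, we get $\eta'P_0\le C(\mathcal C+r)$. If $\mathcal C\ge r$, we are done.

Otherwise $P_0\le Cr/\eta'=o(\ell'^d)$. By Lemma 4, after complementing if necessary, $|U\cap Q_0|\le Cr/\eta'$. Assumption 2 and Lemma 2 then give
$$\mathcal C\ge c\eta'|U\cap Q(z,h')|\ge c\eta'\mathcal P_{\ell'}^{Q(z,h')}(1_U).\qquad∎$$

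We fix $\gamma$ small enough for the three applications of this lemma below. In none of them does $c_1$ depend on $\gamma$.

## 6. Induction over scales

Put $L_k=L(\eta_k)$, $\rho_k=\eta_{k+1}^{-\alpha/(8d)}$, $\delta_0=\eta_0^\beta$ and $\delta_{k+1}=\delta_k+\eta_k^{\beta/20}$. Let $A_0$ consist of all sites, and set

$$H_k=H^0+\bigoplus_xB_x(\eta_0-\eta_k1_{x\in A_k}).$$

Call $z$ *$k$-good* if $(H_k,A_k)$ agrees on $Q(z,L_k/4)$ with some $(\eta_k,\delta_k)$-ideal system, and *$k$-bad* otherwise. This condition is semialgebraic, hence measurable. Obtain $A_{k+1}$ from $A_k$ by removing $Q(z,\rho_k)$ for every $k$-bad $z$.

The construction has three properties.

- Goodness of $z$ depends only on $\omega$ in $Q(z,L_k/3)$, by induction.
- Let $\mathcal F_k$ be the information revealed in forming $H_k$. Then $A_{k+1}$ is $\mathcal F_k$-measurable. Given $\mathcal F_k$, the remaining increments on $A_k$ are independent Brownian motions.
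- Almost surely no finite principal submatrix of $H$ has eigenvalue $E$. Inactive sites are fully revealed, so all the inverses below exist.

Let $p_k$ be the probability that $(H_k,A_k)$, constructed on the torus of side $L_k$, is not $(\eta_k,\delta_k)$-ideal. On any larger torus, a given point is $k$-bad with probability at most $p_k$.

**Proposition 8.** Fix $D\ge300d^2K$ and let $\eta_0$ be small. If $p_0\le\eta_0^D$, then $p_k\le\eta_k^D$ for all $k$.

Work on the torus of side $L_{k+1}$. Write $\eta'=\eta_{k+1}$, $\rho=\rho_k$ and $J=2K+1$.

Suppose first that there is no $k$-bad point. Put $A=A_k$, and let $H'$ be obtained by running the Brownian motions on $A$ to time $\eta_0-\eta'$. Lemma 3 and Proposition 6, with $\eta_*=0$, provide w.o.p. a self-energy $\Sigma$ and a resolvent $G$ for $(H',A)$.

A *defect* is a pair $(X,\mathcal N)$. Here $X$ is a union of at most $J$ cubes of radius $L_k$. The set $\mathcal N$ is a union of cubes of radius $\rho$ centred in $X$, and it must contain the $\rho/2$-neighbourhood of $X$. Thus $|\mathcal N|\le C\eta'^{-\alpha/8}$.

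Given a defect, put $\hat A=A\setminus\mathcal N$. Obtain $H''$ from $H'$ by revealing the remaining noise on $A\cap\mathcal N$, and let $G''=(H''-E-\Sigma1_{\hat A})^{-1}$. The next lemma says that no wave emitted from $X$ can concentrate at a surviving site.

**Lemma 9 (shielding).** On the event that there is no $k$-bad point, w.o.p. the following hold for every defect. On $A\times A$ we have $\|G''-G\|_*\le\eta'^{1/3}$. Every $\psi$ in $G''\ell^2(X)$ or $G''^*\ell^2(X)$ satisfies

$$\|\psi_a\|\le\eta'^{\,1/2+2\beta}\|\psi_{\hat A}\|\qquad(a\in\hat A).\tag{8}$$

*Proof.* The inverses of $G''$ and $G$ differ by an operator on $A\cap\mathcal N$ whose norm is w.o.p. at most $\eta'^{2/5}$. The restriction of $G$ to this set has norm $\prec|\mathcal N|$. A Neumann series gives the first claim.

For (8) we treat $G''$; the adjoint is handled in the same way. Below, *poly* denotes a bound $\eta_k^{-C}$ with $C$ **independent of $K$**. Let $r=\lceil nJ(3L_k)^d\rceil$. Then $\dim\ell^2(X)\le r\le\text{poly}$.

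*Shells.* Put $u=(\eta_k/4r)^{10/\alpha}$. For $1\le j\le4r$, let $\chi_j$ be the indicator of $\{d_A(\cdot,X)\le j(\lceil u^{-3}\rceil+1)\}$. Let $Z_j$ be the set of endpoints of edges across which $\chi_j$ changes. These shells consist of active sites, and their mutual $d_A$-distances are at least $u^{-3}$. They lie within distance poly of $X$, hence in $\mathcal N$ when $K$ is large.

Let $G''^\circ$ be the nominal resolvent of $(H'',\hat A)$. Let $O$ consist of one orbital from each shell. By (F1), (F2), the first claim and Lemma 1,

$$\|G''^\circ_{OO}-m\|=o(1).\tag{9}$$

Define the flux $F(\psi)=\eta'\operatorname{Im}m\,\|\psi_{\hat A}\|^2$. We claim that, for a suitable $\Lambda=\text{poly}$, w.o.p. some shell satisfies

$$|\psi_i|^2\le\Lambda F(\psi)\qquad\text{for all orbitals $i$ in $Z_j$ and all }\psi\in G''^\circ\ell^2(X).\tag{10}$$

Suppose no shell does. In each shell choose a violating orbital and a violating vector, normalized to equal $1$ at that orbital. Combine these vectors with independent coefficients uniform on $[-1,1]$. With positive probability the combination has modulus at least $1/(8r)$ at all the chosen orbitals, while its flux is less than $(4r)^2/\Lambda$. So there are a set $O$ as above and a vector $\psi=G''^\circ\xi$ with

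$$|\psi_i|^2>\Lambda'F(\psi)\quad(i\in O),\qquad\Lambda'=\Lambda/(1024r^4).\tag{11}$$

*This constrains the noise on $O$.* Let $V_i$ be the increment of $B_{ii}$ over $[\eta_0-\eta_k,\eta_0]$. Fix the defect and $O$, and condition on all the data except $V=(V_i)_{i\in O}$. The $V_i$ are independent $N(0,\eta_k/n)$ variables. We may assume $|V_i|\le1$, which holds w.o.p. for all $i$ at once.

Let $\psi(\xi,w)$ be the vector that equals $w$ on $O$ and solves $(H''-E-\eta'm1_{\hat A})\psi=\xi$ off $O$. This linear map does not depend on $V$. The equation on $O$ reads $(V-\mathcal Z)w=\mathcal A\xi$, where $\mathcal Z$ and $\mathcal A$ do not depend on $V$, and $V-\mathcal Z=(G''^\circ_{OO})^{-1}$.

By (9), $\|V-\mathcal Z\|\le C$ and $\operatorname{Im}\mathcal Z\ge c$. Moreover, $F(\psi(0,w))=(w,\operatorname{Im}\mathcal Z\,w)$. Completing the square gives a linear map $\mathcal B$, independent of $V$, with

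$$F(\psi(\xi,w))\ge c\|w-\mathcal B\xi\|^2.$$

Hence $V\mathcal B\xi=(\mathcal Z\mathcal B+\mathcal A)\xi+O(\sqrt F)$. By (11),

$$|V_i-h_i(\xi)|\le\theta:=\frac C{\sqrt{\Lambda'}},\qquad h_i(\xi)=\operatorname{Re}\frac{((\mathcal Z\mathcal B+\mathcal A)\xi)_i}{(\mathcal B\xi)_i}.$$

So the $4r$ independent variables $V_i$ lie near a set with only $2r$ real parameters.

Warren's theorem [14] says that $P$ real quadratic polynomials in $N$ variables take at most $(CP)^N$ sign patterns in $\{-,0,+\}^P$. The cube of the $\theta$-grid in $[-2,2]^O$ containing $h(\xi)$ is determined by the signs of $O(r/\theta)$ such polynomials in $\xi$. Thus the probability that $V$ is this close to some $h(\xi)$ is at most

$$(Cr/\theta)^{2r}\big(C\theta\sqrt{n/\eta_k}\big)^{4r}\le(C\theta rn/\eta_k)^{2r}.$$

There are at most $\text{poly}^{4r}$ choices of $O$, and at most $(2L_{k+1}^d)^J2^r\le4^r$ defects. Taking $1/\theta=\text{poly}$ large makes the union bound negligible. This proves (10).

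*Conclusion.* Let $\psi=G''\xi$ and $\psi^\circ=G''^\circ\xi$. Then $\psi-\psi^\circ=G''(\Sigma-\eta'm)1_{\hat A}\psi^\circ$. By the Ward identity, (10) also holds for $\psi$, with $C\Lambda$ in place of $\Lambda$.

For $a\in\hat A$ we have $\psi_a=-(G''[H'',\chi_j]\psi)_a$. The commutator is supported on $Z_j$, and $d_A(a,Z_j)\ge\rho^{1/2}$. By (F2),

$$\|\psi_a\|\le\text{poly}\cdot\rho^{-\alpha/60}\,\eta'^{1/2}\|\psi_{\hat A}\|.$$

Since $\rho^{-\alpha/60}=\eta'^{\,\alpha^2/(480d)}$, this gives (8) for large $K$. ∎

*Proof of Proposition 8.* Call a configuration *perfect* if it has no $k$-bad point and the conclusions of Proposition 6 and Lemma 9 hold.

*Arbitrary changes inside a defect are harmless.* Take a perfect configuration and a defect. Let $(\hat H,\hat A)$ be any system with $\hat H-H''$ supported on $X\times X$. We show that it is $(\eta',\delta_{k+1})$-ideal.

Use the self-energy $\Sigma1_{\hat A}$, and let $\Delta=(\hat G-G'')_{\hat A\hat A}$. Then $\|\Delta\|\le C/\eta'$. By the resolvent identity, (8) applies to the ranges of $\Delta$ and $\Delta^*$. So $\|\Delta\|_*\le C\eta'^{2\beta}$. Together with (F1), this gives (I1) and (I2).

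Property (I0) holds because $\mathcal N$ is covered by $J$ cubes of radius $2\rho$. In particular, the inactive density increases by at most $C\ell(\eta_k)/\ell(\eta')+|\mathcal N|/\ell(\eta')^d$.

For (I3), apply Lemma 7 with $r=C(1+|\mathcal N|)$, taking for $\mathcal E_1$ the nominal form at level $k$. The matrices $G^\circ_{AA}$ and $\hat G^\circ_{\hat A\hat A}\oplus0$ differ by a matrix of rank at most $3n|\mathcal N|$ and norm at most $C/\eta'$. Hence
$$\mathcal E^\circ(f)\le2\hat{\mathcal E}^\circ(f)+C|\mathcal N|\qquad(0\le f\le1).$$
Assumption 1 now follows from (F3) and Lemma 1. Assumption 2 follows from $\eta'\sum_{b\in U}T_{ab}\le(q\eta'|U|)^{1/2}$, its column version, and $q\le\eta'^{\alpha/2}$. Indeed, the rows and columns of $\hat G^\circ$ and $G$ differ on $\hat A$ by $o(\eta'^{-1/2})$.

*Resampling.* Start from $\omega$. While a $k$-bad point exists, take the first one, $z$, and resample the data in $Q(z,L_k/3)$.

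Fix a sequence $z_1,\dots,z_J$. The $J$ tests of badness use disjoint variables, since the variables tested are then discarded. The probability that $J$ resamplings occur is therefore at most

$$(L_{k+1}^dp_k)^J\le\eta_k^{DJ/2}\le\tfrac12\eta_{k+1}^D.$$

Resampling along any fixed sequence preserves the law of $\omega$, and there are only polynomially many sequences of length less than $J$. So the probability of stopping earlier at a configuration $\omega'$ that is not perfect is negligible.

Suppose that the procedure stops earlier at a perfect $\omega'$. Let $X$ be the union of the cubes $Q(z_j,L_k)$. Let $\mathcal N$ be the union of the cubes $Q(z,\rho)$ over the $k$-bad points $z$ of $\omega$. Each such $z$ lies in $X$, because it is good for $\omega'$. Each $z_j$ is either bad for $\omega$ or within distance $L_k$ of an earlier $z_{j'}$, so it is within $JL_k$ of a bad point of $\omega$. Thus $(X,\mathcal N)$ is a defect.

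Outside $X$, the two configurations have the same data and the same set $A_k$. The level-$(k+1)$ system of $\omega$ is therefore of the form $(\hat H,\hat A)$ above, built from $\omega'$, and it is ideal. Hence $p_{k+1}\le\eta_{k+1}^D$. ∎

## 7. The initial scale

We show that $p_0$ is negligible for both models. Write $\eta=\eta_0$ and take $\Sigma=\eta m$. Property (I0) holds w.o.p.

For (I3) we use Lemma 7 with old scale $1$, the nearest-neighbour form $\|\nabla\phi\|_2^2$, and $r=1$. Its second assumption follows from the bound on $q$. Its first assumption holds if $\mathcal E^\circ$ dominates the Fourier multiplier $c\min(\eta,|p|^2)$, up to an additive error of at most $1$ on functions with values in $[0,1]$.

### Band matrices

Sites are blocks, so $n=W^d$. Take $\eta=n^{-c_2}$, where $c_2\le1/(20d^2)$ is small and independent of $K$. Let $\tilde s$ be the variance matrix of $H^0$ divided by $1-\eta$. It is stochastic and satisfies our assumptions with $c_0/2$.

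Generate $H^0$ by a matrix Brownian motion $H_t$ with variances $t\tilde s$, for $0\le t\le1-\eta$. Put $G_t=(H_t-E-(1-t)m)^{-1}$. Then $G_0=m$ and

$$dG=-G\,dH\,G+G\operatorname{diag}\Big(\sum_j\tilde s_{ij}G_{jj}-m\Big)G\,dt.$$

The entries have variance rate at most $C\eta^{-4}/n$. While $\max_i|G_{ii}-m|\le1$, their drift is at most $C\max_i|G_{ii}-m|/(1-t)$, by the Ward identity. Gronwall's inequality gives, w.o.p.,
$$|G_{ii}-m|\le e_n:=\eta^{-C}n^{-1/2}.$$

Let $(\tau_{ij},\xi)$ be either $(|G_{ij}|^2,1)$ or $(G_{ij}G_{ji},m^2)$. For a fixed vector $\phi$, put $y=\tau(1-t\xi\tilde s)\phi-\xi\phi$. Then $y_0=0$. Itô's formula gives $dy=\tau\tilde s\,y\,dt$ plus terms whose integrals are w.o.p. $O(e_n\|\phi\|_\infty)$, after enlarging $C$ in $e_n$. Also $\|\tau\tilde s\|_{\infty\to\infty}\le C/(1-t)$.

Apply Gronwall's inequality with $\phi=(1-t_1\xi\tilde s)^{-1}1_b$, for $t_1$ in a fine polynomial grid. It follows that, uniformly in $t$, the matrices $T$ and $R$ are entrywise within $e_n$ of the compressions to block-constant functions of

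$$(1-t\tilde s)^{-1}\qquad\text{and}\qquad m^2(1-tm^2\tilde s)^{-1}.$$

Choose $c_2$ so that $e_nL_0^{2d}\le\eta$.

The lower bound on the variances within a block gives $\tilde s\ge-1+c$ as an operator. Since $|m|=1$ and $|1-m^2|\ge c$, we get $\|R\|\le C$.

Let $\Theta_t$ be the first compression. It is a convolution operator. The lower bound on adjacent blocks and Jensen's inequality show that its symbol is at most $(1-t+ct|p|^2)^{-1}$. The symbol equals $(1-t)^{-1}$ at $p=0$. As $d\ge3$, it follows that $T_{ab}\le C$ at all times. At the final time it also follows that $q\le C\eta^{1/2}$ and that $\mathcal E^\circ$ has the required lower bound.

Finally, stop when some $\|G_{ab}\|$ reaches $b(\eta)$. Since $T_{ab}\le C$, the Ward identity bounds the matrix variance rates of $G_{ab}$ by $Cb(\eta)/(1-t)$. The integrated drift is $o(1)$. By (M), w.o.p.
$$\|G_{ab}\|\le Cb(\eta)^{1/2}\log^{3/2}(1/\eta)<b(\eta).$$
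This verifies (I1)–(I3).

### The Anderson model

Here $n=1$, $\eta=\lambda^2$ and $H^0$ is deterministic. By Lemma 2 we may compute on $\mathbb Z^d$. Put $e(k)=2\sum_j\cos k_j$, $z=E+\eta m$ and $\hat G(k)=(e(k)-z)^{-1}$. We use

$$G_{0x}=\mathrm i\int_0^\infty e^{\mathrm izt}\prod_j(-\mathrm i)^{x_j}J_{x_j}(2t)\,dt$$

and the standard Bessel bound $|J_\nu(t)|\le C(1+t)^{-1/4}(1+|t-|\nu||)^{-1/4}$.

These give $|G_{0x}|\le C$ and $|G_{00}-m|\le C\eta^{1/2}$. Also $\operatorname{Im}m\ge c$ on $I$, since the density of states is a convolution of arcsine densities. The part $t>\theta$ of the integral is $O(\theta^{-1/2})$, uniformly in $x$. The part $t\le\theta$ has $\ell^2$ norm at most $\theta$. Taking $\theta=\eta^{-1/5}$ gives $q\le C(\eta\theta^4+\theta^{-1})\le C\eta^{1/5}$.

The symbol of $R$ is $\int\hat G(k)\hat G(p-k)\,dk$. If $p$ is close to $(\pi,\dots,\pi)$, then $|e(k)+e(p-k)-2z|\ge\kappa/2$. Partial fractions bound the symbol by $C\|\hat G\|_1\le C\eta^{-1/2}$. For other $p$ it is bounded by

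$$\iint e^{-c\eta(t+t')}\prod_j\big|J_0(2|t+t'e^{\mathrm ip_j}|)\big|\,dt\,dt'\le C\iint\frac{e^{-c\eta(t+t')}\,dt\,dt'}{\sqrt{t+t'}\,(1+|t-t'|)}.$$

Thus $\eta\|R\|\le C\eta^{1/2}\log(1/\eta)$.

The symbol of $\mathcal E^\circ$ is comparable to $\eta^2\int|\hat G(k+p)-\hat G(k)|^2dk$. It is at least $c\min(\eta,|p|^2)$ provided that

$$\big|\{k:\ |e(k)-E|\le\eta,\ |e(k+p)-e(k)|\ge c|p|\}\big|\ge c\eta.$$

By compactness, it suffices to check two things on the set where $e(k)=E$ and all $\sin k_j\ne0$. First, $u\cdot\nabla e(k)$ does not vanish identically for any unit vector $u$. This follows by flipping the sign of each $k_j$.

Second, $e(k+p)-e(k)$ does not vanish identically for any $p\ne0$. If it did, sign flips would force $p_j\in\{0,\pi\}$ for all $j$. Then $\sum_{j:p_j=\pi}\cos k_j$ would vanish on an open part of the hyperplane $\sum_j\cos k_j=E/2$. This is impossible for $E\ne0$. So (I1)–(I3) hold.

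## 8. Proof of Theorems A and B

From now on, $G=(H-E-\mathrm i\eta)^{-1}$ is the true resolvent. By Section 7 and Proposition 8, $p_k\le\eta_k^D$ for all $k$, with $D$ as large as we wish.

**Lemma 10.** Let $G^A=(H-E-\mathrm i\eta1_A)^{-1}$ and $X=\sum_{i\notin A}\operatorname{Im}G_{ii}$. Then $\sum_{i\in A}|G_{ii}-G^A_{ii}|\le10X$.

*Proof.* We have $\|G1_{A^c}\|_{HS}^2=\|1_{A^c}G\|_{HS}^2=X/\eta$. Let $Q$ project onto the right singular vectors of $G1_{A^c}$ with singular value above $1/(2\eta)$. Its rank is at most $4\eta X$.

Put $P=1_{A^c}-Q$ and $G_1=(G^{-1}+\mathrm i\eta P)^{-1}$. Then
$$G_1-G=-\mathrm i\eta GP(1+\mathrm i\eta PGP)^{-1}PG$$
has trace norm at most $2X$. The matrix $(G_1-G^A)_{AA}$ has rank at most $4\eta X$ and norm at most $2/\eta$. ∎

**Proof of (a).** Put $\eta'=\eta/\operatorname{Im}m$. In both models $\eta'\le\eta_0^{10d}$. Choose $k$ with $\eta_{k+1}^{10d}<\eta'\le\eta_k^{10d}$. By the truncation argument of Lemma 2, with all sites active, we may assume $L\le L(\eta)$; this costs a negligible error in expectation. The hypothesis $\eta\ge L^{-d+\varepsilon}$ gives $L\ge L_k$ and $\eta'^{\,1+2\alpha}L^d\ge c$.

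Outside an event of probability at most $\eta\,\eta_k^{D/2}$, there is no $k$-bad point and the conclusions of Proposition 6 hold with $\eta_*=\eta'$. This flow reveals all of $H$ and ends with $\Sigma=\mathrm i\eta$. Hence
$$|G^{A_k}_{ii}-m|\le\delta:=\eta_0^{\beta/21}\qquad\text{on }A_k.$$

Write $G_{ii}=(H_{ii}-\zeta_i)^{-1}$, where $\zeta_i$ does not depend on $H_{ii}$ and $\operatorname{Im}\zeta_i>0$. Then

$$\int_{\mathbb R}\operatorname{Im}G_{ii}\,dH_{ii}=\pi.\tag{12}$$

The event $i\in A_j\setminus A_{j+1}$ is $\mathcal F_j$-measurable. On this event, $H_{ii}$ still contains an independent Gaussian of variance $\eta_j/n$. Therefore

$$\mathbb E\big[\operatorname{Im}G_{ii}\,1_{i\notin A_k}\big]\le C\sum_j(n/\eta_j)^{1/2}\rho_j^dp_j\le\eta_0^{D/2}.$$

Similarly, $\mathbb P(i\notin A_k)\le\eta_0^{D/2}$.

Now use Lemma 10, and the bound $|G_{ii}|\le1/\eta$ on the exceptional event. The average over $i$ of $\mathbb E(|\operatorname{Im}G_{ii}-\operatorname{Im}m|-\delta)_+$ is at most $C\eta_0^{D/2}$. By translation invariance, each term is at most $Cn\eta_0^{D/2}$. Since $D$ is arbitrary, (a) follows.

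**Proof of (b).** Apply (a) with $\varepsilon/2$ and $\eta=L^{-d+\varepsilon/2}$. We have

$$\sum_{|E_\nu-E|\le\eta}|\psi_\nu(i)|^2\le2\eta\operatorname{Im}G_{ii}.$$

If one term on the left exceeds $L^{-d+\varepsilon}$, then $\operatorname{Im}G_{ii}>\operatorname{Im}m+1$. By (a), the expected sum of such terms is at most $C\eta W^{-D}$, or $C\eta\lambda^D$ for the Anderson model. Cover $I$ by $O(1/\eta)$ such windows, average over $i$, and adjust $D$.

**Proof of (c).** Let $L=\infty$. For almost every $E$, all the boundary values below exist almost surely. For such $E\in I$, part (a) shows that the event $\Omega=\{\operatorname{Im}G_{ii}(E+\mathrm i0)>0\}$ has positive probability.

Let $F$ be a finite set of orbitals containing $i$. Condition on the entries of $H$ outside $F\times F$. By the Schur complement formula, $\operatorname{Im}G_{ii}(E+\mathrm i0)$ is a rational function of the remaining Gaussian variables. It therefore vanishes either identically or almost nowhere. So, up to a null set, $\Omega$ does not depend on any finite set of entries. Kolmogorov's zero–one law gives $\mathbb P(\Omega)=1$.

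By Fubini's theorem, almost surely the spectral measure $\mu_i$ has positive density almost everywhere on $I$. In particular, $I$ lies in the spectrum.

Purity follows by the Simon–Wolff argument [16]. The singular part of $\mu_i$ on $I$ is carried by

$$\mathcal S=\Big\{E\in I:\ \liminf_{\eta\downarrow0}\operatorname{Im}\zeta_i(E+\mathrm i\eta)=0\Big\},$$

because $\operatorname{Im}G_{ii}\le1/\operatorname{Im}\zeta_i$. This set does not depend on $H_{ii}$, and by the preceding paragraph it is almost surely Lebesgue null. By (12), the average of $\mu_i$ over $H_{ii}$ has a bounded density. Hence $\mu_i(\mathcal S)=0$ almost surely, for every $i$. ∎
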